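\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\Tr}{\mathrm{Tr}\,}

\begin{document}

\title{A metallic phase for two-dimensional random band matrices with symplectic symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study block band matrices on $\mathbb{Z}^2$ with nearest-neighbour hopping and independent, $Sp(W)$-invariant diagonal blocks with Cauchy eigenvalues. The block size $W$ is large but fixed. We prove that, at every energy of a given compact interval, the conductance of an annulus of size $L$ is at least $c(W+\log L)$ with high probability, uniformly as $L\to\infty$. Thus the model has the two-dimensional metallic phase predicted by Hikami, Larkin and Nagaoka. The proof is a renormalization scheme for the scattering matrix, in which weak antilocalization is established on every scale.
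\end{abstract}

\section{Introduction}

Random band matrices (RBM) are a basic model of the Anderson metal--insulator transition. In dimension one they have a crossover at band width $W\sim\sqrt N$, predicted in \cite{FM}. It was first proved for characteristic polynomials by the transfer matrix method; the real symmetric block model was treated by Shcherbina \cite{Sh}. The corresponding statements for eigenvectors and eigenvalues are now known as well \cite{YY,ER,Dr,GR}. In this dimension the symmetry class does not change the order of the threshold, and for fixed $W$ all states are localized.

In dimension two the symmetry class is expected to decide the phase. Scaling theory \cite{AALR} predicts localization for real symmetric matrices, and a recent preprint \cite{OA2} proves pure point spectrum for the real Anderson model on $\mathbb Z^2$ with uniform potential at every disorder. For quaternion self-dual matrices, which describe spin--orbit scattering, Hikami, Larkin and Nagaoka \cite{HLN} found that the first interference correction has the opposite sign. A large conductance should then \emph{grow} like the logarithm of the size. Hence there should be a metallic phase, and a true Anderson transition, in two dimensions. See \cite{Ef,EM} for the physical theory and the numerical evidence.

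To our knowledge this prediction has not been proved for any model of the symplectic class. The delocalization results for two-dimensional RBM \cite{DYYY,LY} require $W$ to grow with the volume. The strongest one, due to Lai and Yang \cite{LY}, treats the complex Hermitian case with band width at least $(\log N)^{1+\epsilon}$. The preprint \cite{OA3} on absolutely continuous spectrum at fixed disorder concerns $d\ge3$. In the plane, topological arguments \cite{GKS} show that localization fails somewhere near each Landau level, but they do not produce an interval of such energies. The purpose of this paper is to prove the existence of the metallic phase at fixed $W$.

We consider a model of Wegner's orbital type \cite{We} with Lloyd's distribution of the disorder \cite{Ll}. On $\ell^2(\mathbb{Z}^2)\otimes\mathbb{C}^{2W}$ let
\begin{equation}\label{H}
H=\mathcal A\otimes 1+\bigoplus_{j\in\mathbb{Z}^2}U_j\big(\mathrm{diag}\{v_{j1},\dots,v_{jW}\}\otimes1_2\big)U_j^* .
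\end{equation}
Here $\mathcal A$ is the adjacency matrix of $\mathbb{Z}^2$, the $U_j$ are Haar distributed in the unitary symplectic group $Sp(W)$, the $v_{j\alpha}$ have density $\lambda/\pi(v^2+\lambda^2)$, and all these variables are independent.

To define the conductance, turn $\Omega_{\rm in}=\{|j|\le L\}$ and $\Omega_{\rm out}=\{|j|>2L\}$ into reservoirs by replacing the diagonal blocks there with $-i\lambda$. Call the resulting operator $H_L$. The Landauer conductance of the annulus between the reservoirs is
\[
\mathfrak g_L(E)=4\lambda^2\big\|1_{\rm out}(H_L-E)^{-1}1_{\rm in}\big\|_2^2 ,
\]
the sum of all transmission probabilities from one reservoir to the other. Our main result is the following.

\begin{theorem}\label{thm}
Let $\lambda>0$, $N>0$, and let $I\subset\mathbb{R}$ be compact. There are $c>0$ and $W_0$ such that for all $W\ge W_0$, $E\in I$ and $L\ge W$,
\[
\mathbf{P}\big\{\mathfrak g_L(E)\ge c\,(W+\log L)\big\}\ge1-(W+\log L)^{-N}.
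\]
\end{theorem}

\begin{corollary}\label{cor}
Fix $W\ge W_0$ and $E\in I$, and let $G^{(L)}$ be the resolvent at $E$ of the restriction of $H$ to $\{|j|\le2L\}$. With probability tending to one as $L\to\infty$, there are sites with $|j|=2L$, $|j'|\le L$ and $\|G^{(L)}_{jj'}\|\ge L^{-7}$. In particular, the fractional moments of the finite-volume resolvent decay exponentially at no energy of $I$.
\end{corollary}

For the same $W$ and large $|E|$ the fractional moments do decay exponentially, by \cite{AM} applied conditionally on the $U_j$. So both phases occur for one and the same operator. We make no claim about the spectral type in $I$. The Cauchy law is used in an essential way, and Gaussian blocks are not covered.

Several known ideas enter the proof. Absorbing probes go back to B\"uttiker \cite{Bu}, and their relation to phase averaging is discussed in \cite{FSPB}. The treatment of random Gaussian elimination as a matrix martingale is due to Kyng and Sachdeva \cite{KS}. The induction with at most one bad region per box follows Fr\"ohlich and Spencer \cite{FS} and von Dreifus and Klein \cite{DK}. Lemma \ref{l:fair}(ii) is a version of the weak $L^1$ bound of \cite{AENSS}.

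\subsection{Notation}

\begin{itemize}
\item $x,y,z$ denote \emph{orbitals} $(j,\alpha)$, located at the site $j$. Distances are taken in the sup norm. Matrix entries indexed by orbitals are $2\times2$ blocks.
\item For $2\times2$ matrices, $\langle X,Y\rangle=\frac12\tr X^*Y$, $|X|^2=\langle X,X\rangle$, $X_0=\frac12\tr X$, $\tilde X=\tr X-X$, and
\[
[X]=|X|^2-2|X_0|^2 .
\]
\item $\|\cdot\|$ is the operator or $\ell^2$ norm. For matrices, $\|\cdot\|_2$ and $\|\cdot\|_4$ are Schatten norms.
\item $g$ is a large parameter. A quantity is \emph{negligible} if it is $O(g^{-N})$ for every $N$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.
\item We fix a large integer $q$ and put $\beta_1=c_1q^{-2}$, where $c_1$ is a small absolute constant. Further, $\beta=\beta_1/100$ and $\eps=g^{-\beta/100}$.
\item A small exponent $b>0$ is chosen last, and $R=g^b$. We write $X\prec Y$ or $X=O_\prec(Y)$ if $|X|\le R^CY$ with $C$ independent of $b$. Thus $R^C$ is smaller than any other positive power of $g$ that occurs.
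\end{itemize}

\section{Scattering representation}

After conjugation by $\bigoplus U_j$ the operator (\ref{H}) becomes $H_0+\mathrm{diag}(v_x)$, where $(H_0)_{jj'}=\mathcal A_{jj'}U_j^*U_{j'}$. A \emph{state} is a family $z_x$ with $\eta_x=\Im z_x\ge0$ and $z_x=i\lambda$ for all but finitely many $x$. Put
\[
G=(H_0-E-\mathrm{diag}(z_x))^{-1},\qquad S=1+2i\eta^{1/2}G\eta^{1/2}.
\]
The matrix $S$ is unitary and self-dual, $S_{yx}=\tilde S_{xy}$. In particular $S_{xx}=s_x$ is a scalar, and we set $\theta_x=1-|s_x|^2$. An orbital is a \emph{probe} if $\eta_x>0$ and is \emph{closed} otherwise. The \emph{flux} between two sets is $\Phi(U,V)=\|S_{VU}\|_2^2=\Phi(V,U)$. A probe has \emph{range} $r$ if its flux to the orbitals farther than $r$ is negligible.

A \emph{move} of the probe $y$ with parameter $|w|\le1$ replaces $z_y$ by $z_y'$, where $w=(z_y'-z_y)/(z_y'-\bar z_y)$. By the resolvent identity, for $x,z\ne y$,
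\begin{equation}\label{move}
S'_{xz}=S_{xz}+\zeta S_{xy}S_{yz},\quad \zeta=\frac{w}{1-ws_y},\quad
S'_{xy}=\frac{\sqrt{1-|w|^2}}{1-ws_y}S_{xy},\quad s'_y=\frac{s_y-\bar w}{1-ws_y}.
\end{equation}
We have dropped a unimodular factor common to the row and the column $y$; this only rotates the parameters of later moves.

A random move is \emph{fair} if, given the past, $\E w^m=0$ for all $m\ge1$. Then $\E\zeta^m=0$, and more generally holomorphic functions and Poisson integrals in $z_y$ are martingales. \emph{Closing} $y$ means the fair move with $w$ uniform on the unit circle; for it $\E|\zeta|^2=1/\theta_y$. Closing a probe with $z_y=i\lambda$ produces the Cauchy law. Hence $\mathfrak g_L$ has the law of $\Phi(\Omega_{\rm in},\Omega_{\rm out})$ after all probes of the annulus have been closed in the \emph{initial state} $z\equiv i\lambda$.

\begin{lemma}\label{l:fair}
Let $S'$, $G'$ be obtained from $S$, $G$ by finitely many fair moves in a set $Y$.

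(i) For a fixed orthogonal projection $P$ supported off $Y$,
\[
\E\big\{\|P(S'-S)1_{Y^c}\|_2^2+\|PS'1_Y\|_2^2\big\}=\|PS1_Y\|_2^2 .
\]
In particular, for disjoint $U,V$ the flux $\Phi(U,V)$ is a supermartingale under moves in $U\cup V$.

(ii) We have $G'=G+2iG\eta^{1/2}\Xi\eta^{1/2}G$, where $\Xi$ is supported on $Y$ and
$\E\|A\Xi B\|_2^{1/2}\le C\|A\|_2^{1/2}\|B\|_2^{1/2}$ for all fixed $A,B$.
\end{lemma}
\textit{Proof.} Part (i) follows from unitarity and $\E PS'1_{Y^c}=PS1_{Y^c}$.

In (ii), $\Xi=w(1-S_{YY}w)^{-1}$, where $w$ is the diagonal matrix of total displacements. This is a block of $(1-X)^{-1}$ with the contraction $X=\left(\begin{smallmatrix}0&w\\S_{YY}&0\end{smallmatrix}\right)$. For $r<1$ the function $F(w)=\langle a,(1-rX)^{-1}a\rangle$ is holomorphic and has positive real part, so $\E|F|^{1/2}\le\sqrt2\,\Re\E F^{1/2}=\sqrt2\|a\|$. Polarization and Fatou's lemma give the claim for rank-one $A,B$. Applying $A\Xi B$ to independent Gaussian vectors gives the general case. $\Box$

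We shall also cut the lattice. If two states agree on a set with indicator $\chi$, then
\begin{equation}\label{cut}
G_1\chi-\chi G_2=G_1(\chi H_0-H_0\chi)G_2 .
\end{equation}
If the boundary of the set lies in a band $\mathcal B$ on which $z=i\lambda$, we can use in addition $\|1_{\mathcal B}G\eta^{1/2}\|\le\lambda^{-1/2}$.

\section{The ladder operator}

In the states of interest all $s_x$ are close to one number $s$ with $\theta=1-|s|^2\ge c$. On functions $u$ from the probes to $2\times2$ matrices define
\[
(\cT u)_x=\theta^{-1}\sum_{y\ne x}S_{xy}u_yS_{xy}^*,\qquad \Lambda=\mathrm{diag}(\theta_x/\theta)-\cT .
\]
The scalar part of $\cT$ is the symmetric kernel $T_{xy}=|S_{xy}|^2/\theta$, $T_{xx}=0$. Unitarity gives $\Lambda1=\Lambda^*1=0$ and
\begin{equation}\label{energy}
\Re\langle u,\Lambda u\rangle=\frac1{2\theta}\sum_{x,y}|u_xS_{xy}-S_{xy}u_y|^2 .
\end{equation}
By (\ref{move}), \emph{the mean of $\Lambda$ after closing $y$ is the Schur complement of $\Lambda$ which eliminates $y$}.

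Choose a unit of length and call the unit squares \emph{cells}. Let $K$ be the function with Fourier transform $e^{-\eps^4|\xi|^2}/(1+|\xi|^2)$, and for $n\asymp g$ put $(\cK u)_x=n^{-1}\sum_yK(x-y)(u_y)_0$.

\begin{definition}\label{d:reg}
A state is $\delta$-regular in a region if $\|\cT-\cK\|\le\delta$ on the probes of the region, and each square of side $r\ge\eps^{10}$ in it contains $(1\pm\delta)nr^2$ probes.
\end{definition}
For the initial state we use instead the lattice unit, $n=W$ and the kernel $\cK$ of Appendix A, and we drop the condition on squares.

Let $n_a$ be the number of probes in the cell $a$, let $\chi_a$ be the bilinear tent function at its centre, and define the local conductivity
\[
\sigma_a=\frac12\sum_{x,y}\chi_a\Big(\frac{x+y}2\Big)T_{xy}\,(x-y)(x-y)^t ,
\]
the sum being restricted to pairs within the range. Finally let
\[
\mathcal D(u)=\min_{\bar u}\Big\{\|u-\bar u\|^2+n\sum_{a\sim a'}|\bar u_a-\bar u_{a'}|^2\Big\},
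\]
where $\bar u$ is scalar and constant on cells.

\begin{lemma}\label{l:reg}
Let a state be $\delta$-regular, $\eps^2\le\delta\le\eps^{1/20}$, with range $O_\prec(1)$. Then, with some $\sigma\asymp g$ and away from the boundary of the region,
\begin{gather}
|n_a-n|+\|\sigma_a-\sigma\|\prec\delta g,\qquad \sum_{x\in a}|(\Lambda f)_x|^2\prec\delta^2g\quad\text{for each coordinate function }f,\label{hom}\\
\mathcal D(u)\prec\Re\langle u,\Lambda u\rangle .\label{coer}
\end{gather}
Except for the initial state, $\sigma=n$.
\end{lemma}
\textit{Proof.} For $\cK$, (\ref{hom}) is a statement about Riemann sums. The passage to $\cT$ costs $\|\cT-\cK\|$ times norms of functions with support and size $O_\prec(1)$. For $\sigma_a$ we first write $\chi_a$ as an absolutely convergent Fourier integral.

The graph Laplacian of $\cK$ satisfies (\ref{coer}), since its kernel is at least $c/n$ between adjacent cells. It remains to note the following. If $X$ has range $O_\prec(1)$ and a symmetric scalar part, and $X1=X^*1=0$, then
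\begin{equation}\label{ward}
|\langle u,Xu\rangle|\prec\|X\|\,\mathcal D(u).
\end{equation}
Indeed, $\langle\bar u,X\bar u\rangle=-\frac12\sum\langle1_a,X1_{a'}\rangle|\bar u_a-\bar u_{a'}|^2$, while $X\bar u$ and $X^*\bar u$ depend only on differences of $\bar u$ within the range. $\Box$

We call a state \emph{$\delta$-admissible} in a region if (\ref{hom}) and (\ref{coer}) hold there, the range is $O_\prec(1)$, and $|s_x-s|\prec\eps^2$. We allow one \emph{defect}. This is a square of side $O_\prec(1)$, with $O(g)$ probes per cell, in which (\ref{hom}) is not required. It may contain a set $\cZ$ of probes on which nothing is assumed. These are left out of all norms and bounds, and functions are extended to them by zero. The \emph{leak} of the defect is $\sum_{y\in\cZ}\theta_y$.

The next proposition concerns only the Schur complements of a fixed $\Lambda$. All regions here and below contain at most $g^C$ probes.

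\begin{proposition}\label{p:hom}
Let $g^{-1/50}\le p\le1$. Let the state be $\delta$-admissible near $\Omega$, with $T_{xy}\le p$ and leak at most $pg$. Put each probe of $\Omega$ in $F$ with probability $p$, independently, and otherwise in $Y$. Set $\hat\cT=\cT_{FF}+\cT_{FY}\Lambda_{YY}^{-1}\cT_{YF}$. Then w.o.p.:

(i) $\|\Lambda_{YY}^{-1}\|\prec1/p$ and $|\langle v',\hat\cT v\rangle|\prec\|v'\|_\star\|v\|_\star$, where
\[
\|v\|_\star=\sqrt p\,\|v\|+\min\Big\{\|v\|,\ g^{-1/2}\sum_x|v_x|\Big\}.
\]

(ii) Let $\cK'$ correspond to the new unit $\sqrt{\sigma/pn}$ and to $n'=\sigma$. At distance at least $p^{-1/2}\log^2g$ from the boundary of $\Omega$,
\[
\|\hat\cT-\cK'\|\prec\delta^{4/3}+\bar\delta+\eps^2+p^{1/4}.
\]
Here $\bar\delta g$ is any bound for the averages of $n_a-n$ and $\sigma_a-\sigma$ over squares of side $p^{-1/4}$. One may always take $\bar\delta\prec\delta+\sqrt p$.
\end{proposition}
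The proof is given in Appendix B.

\section{The construction and a sketch of the proof}\label{s:constr}

We close the probes gradually, in \emph{levels} $k=0,1,\dots$. Level $k$ has a unit $\ell_k$, a parameter $g=g_k$ and a value $s=s^{(k)}$. Its cells are centred on $\ell_k\mathbb Z^2$. Level $0$ is the initial state, with $\ell_0=1$, $g_0=W$ and $s^{(0)}$ the common value of the $s_x$.

The instruction for a move will depend only on finitely many earlier moves nearby, which we call its prerequisites. A \emph{partial state} results from a finite set of moves that contains the prerequisites of its members. One passes from a partial state to a larger one by fair moves. The \emph{level $k$ state of $\Omega$} is the smallest partial state in which all moves up to level $k$ have been made in $\Omega$.

A cell of level $k$ is \emph{good} if the level $k$ state of the square of radius $4R\ell_k$ around it has the following properties within radius $2R\ell_k$: it is $\eps$-regular with $n=g_k$, $|s_x-s^{(k)}|\le\eps^2$, and $T_{xy}\le g^{-1/2}$. Compute $n_a$ and $\sigma_a$ in this state, using pairs at distance at most $R\ell_k$. Let $n^{(k)}$ and $\sigma^{(k)}$ be their means conditioned on the cell being good. By lattice symmetry $\sigma^{(k)}$ is a scalar. We set
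\[
g_{k+1}=\sigma^{(k)},\qquad \ell(t)=\ell_k\big(e^t\sigma^{(k)}/n^{(k)}\big)^{1/2}.
\]
The passage to level $k+1$ has two stages.

\emph{Thinning.} Let $J=2\lceil\log_2(4/\beta_1)\rceil+2$. Choose $t_k=24J\log g+O(1)$ so that $\ell_{k+1}=\ell(t_k)$ is an odd multiple of $\ell_k$, and divide $[0,t_k]$ into $J$ equal \emph{epochs}. Probes are discarded by the following rules, and all discarded probes are closed.
\begin{itemize}
\item Each probe is discarded at an independent exponential time of mean one. Within distance $g^3\ell_k$ of a bad cell this time is conditioned to be less than $t_k$.
\item At the end of an epoch that began at time $t$, we discard all remaining probes that have another one within distance $g\ell(t)$. We call this \emph{pruning}.
\item If more than $2g_{k+1}$ probes finally remain in a cell of level $k+1$, all of them are discarded.
\end{itemize}

\emph{Tuning.} Let $s^{(k+1)}$ be obtained by moving $s^{(k)}$ towards $0$ by $\min\{|s^{(k)}|,\eps^{1.1}\}$. For a remaining probe $x$, let $\hat s_x$ be the value of $s_x$ in the smallest partial state in which the thinning is complete within distance $g^{b/3}\ell_{k+1}$ of its cell. If $|\hat s_x-s^{(k+1)}|\le2\eps^{1.1}$, let $w_*=O(\eps^{1.1})$ be the parameter that takes $\hat s_x$ to $s^{(k+1)}$ in (\ref{move}). Otherwise let $w_*=0$. With $\upsilon=C\eps^{1.1}$ and $P_{w_*}$ the Poisson kernel, $x$ makes the fair move with law
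\[
(1-\upsilon)\delta_{w_*}+\big(1-(1-\upsilon)P_{w_*}(e^{i\varphi})\big)\frac{d\varphi}{2\pi}.
\]

The prerequisites of a thinning move are declared to be all earlier moves within distance $2\ell_{k+1}$. Thus the level $k$ state of $\Omega$ involves only sites within $3g^{b/3}\ell_k$ of $\Omega$. At untouched sites the potential is scalar, so the $U_j$ there do not affect the quantities considered. Consequently, cells more than $10R\ell_k$ apart are independent.

\begin{proposition}\label{p:ind}
Let $N$ be large enough and $W\ge W_0(N)$. For every $k$, with $g=g_k$:
\begin{itemize}
\item[$(A_k)$] A cell of level $k$ is bad with probability at most $g^{-N}$.
\item[$(B_k)$] Let $k\ge1$, and take the level $k$ state of a square ring of thickness $g^{b/2}\ell_k$ and radius at most $g^3\ell_k$. With probability at least $1-1/g$, the flux between the two sides of the middle third of the ring is at most $1/g$.
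\item[$(C_k)$] $g_k\ge c(W+\log\ell_k)$.
\end{itemize}
\end{proposition}

Level $0$ is checked in Appendix A. In Section \ref{s:round} we show that, while the entries of $S$ are small, $\Lambda$ follows its Schur complements. Together with Proposition \ref{p:hom} and independence, this improves the error $\eps$ to $\eps^{4/3}$. Since $W$ is fixed, bad cells occur on all scales. Section \ref{s:defect} removes an isolated cluster of them, and Section \ref{s:step} deduces $(A_{k+1})$ and $(B_{k+1})$.

None of this prevents $g_k$ from slowly decreasing. By (\ref{move}), closing $y$ changes the mean of $\frac12\sum|S_{xz}|^2(f_x-f_z)^2$ by $[\mu_y]/\theta_y$, where $\mu_y=(S^*fS-f)_{yy}$. The scalar part of $\mu_y$ enters $[\mu_y]$ with a minus sign and its three spin components with a plus sign. In Section \ref{s:wal} we prove that the spin components dominate, which gives $(C_{k+1})$.

\section{Analysis of the thinning}\label{s:round}

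In this section the probes of $\Omega\setminus\cZ$ are \emph{active} and all others are \emph{frozen}. Put $I_x=\sum_zT_{xz}^2$, the sum being over active probes. We assume that initially, for active $x,z$,
\begin{equation}\label{ti}
T_{xz}\prec\tau,\qquad I_x\prec\iota,\qquad\text{where }\ \tau^2+1/g\prec\iota\prec\tau .
\end{equation}
A \emph{round} with parameter $p$ closes the active probes at independent rate one times during $0\le t\le t_*=\log(1/p)$.

\begin{lemma}\label{l:round}
Let $g^{-1/50}\le p\le g^{-\beta}$, $\tau\le p^8$ and $\delta\prec\eps$. Let the state be $\delta$-admissible within distance $2p^{-1/2}\log^2g$ of $\Omega$, with leak at most $pg$. Let $\hat\cT(t)$ be the operator of Proposition \ref{p:hom}, with $F$ the set of probes active at time $t$. Then w.o.p., for all $t\le t_*$ and active $x,z$,
\begin{gather}
I_x(t)\prec\iota,\qquad|S_{xz}(t)-S_{xz}(0)|\prec\sqrt\iota,\qquad\|\cT(t)-\hat\cT(t)\|\prec p^2,\label{r1}\\
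I_x(t_*)\prec\sqrt p\,\iota+\tau^2+1/g .\label{r2}
\end{gather}
The range of the active probes is $O_\prec(e^{t/2})$, and at time $t_*$ it is at most $g^{b/20}p^{-1/2}$. The flux between two frozen sets farther apart than twice this range stays negligible if it was so initially.
\end{lemma}
\textit{Proof.} We stop the process when a bound on $T$, $I$ or $s_x$ is exceeded by a suitable factor $R^C$. The estimates below show that w.o.p.\ this does not happen. Before that time $|\zeta|\le C$.

\emph{The operator.} Add to $\Lambda(t)$ the terms $\Lambda_{\cdot y}\Lambda_{yy}^{-1}\Lambda_{y\cdot}$ of the closed probes, each evaluated just before its closing. The sum is a martingale that starts at $\Lambda(0)$, and its Schur complement on the active probes is $\Lambda(t)$. Its increment $X_y$ at the closing of $y$ consists of $u\mapsto\zeta S_{xy}\sum_zS_{yz}u_zS_{xz}^*$, the conjugate term, and $(|\zeta|^2-1/\theta_y)\cT_{xy}\cT_{yz}$, up to bounded factors. Since $\|S\|\le1$,
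\[
\|X_yu\|^2+\|X_y^*u\|^2\prec\tau\sum_zT_{yz}|u_z|^2 .
\]
Summing over $y$, we see that the variance rate is $O_\prec(\tau)$. By Freedman's inequality (Appendix A) the martingale moves by $O_\prec(\sqrt\tau)$. Proposition \ref{p:hom}(i) then gives $\|\cT(t)-\hat\cT(t)\|\prec\sqrt\tau/p^2\le p^2$.

\emph{The entries.} Each $S_{xz}$, including $s_x$, is a martingale with jumps $O_\prec(\tau)$ and variance rate at most $C\sum_yT_{xy}T_{yz}\le C\max I$. Next, a fair move of $y$ gives
\begin{equation}\label{T2}
\E T_{xz}'^2-T_{xz}^2\le C\,\E|\zeta|^2\big(T_{xz}T_{xy}T_{yz}+T_{xy}^2T_{yz}^2\big).
\end{equation}
Each term of $I_x$ is also removed at rate one. So, with $T_x$ the row of $T$, the drift of $I_x$ is at most $-I_x+C\langle T_x,TT_x\rangle+CI_x\max I$. This is always at most $CI_x$. For $t\ge C\log R$ it is at most $-I_x/2+O_\prec(1/g)$, by Proposition \ref{p:hom}(i). By unitarity, the variance rate of $I_x$ and the squares of its jumps are $O_\prec(\tau^2I_x+\tau^4)$. Hence $(I_x+\tau^2+1/g)^{1/2}$ has jumps $O_\prec(\tau)$ and variance rate $O_\prec(\tau^2)$. Concavity of the root, variation of constants and Freedman's inequality give (\ref{r1}) and (\ref{r2}).

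\emph{The range.} Fix a time $t'\le t_*$ and let $D=\max\{R^C,e^{t'/2}\log g\}$. We claim that the part $T^{>}$ of $T(t)$ with $|x-z|>D$ has norm $o(1)$ for $t\le t'$. Entrywise, $T^>$ is bounded by a multiple of the average of $T-e^{i\xi x}Te^{-i\xi x}$ over a Gaussian $\xi$ of size $1/D$. In this average we may replace $\cT$ by $\hat\cT$.

If $t\le C\log R$, conjugation by $e^{i\xi x}$ changes $\Lambda(0)$ by $O_\prec(|\xi|)$, and so it changes $\hat\cT$ by $O_\prec(|\xi|e^{2t})$. For larger $t$, observe that the scalar entries of $\hat\cT$ are sums of nonnegative terms over paths in $Y$. They only increase if we thin a neighbourhood of $\Omega$ as well, and then Proposition \ref{p:hom}(ii) applies on all of $\Omega$. This proves the claim.

Now let $\omega_{xz}=(1+|x-z|/mD)^m$ and $\mathcal J=\sum T_{xz}^2\omega_{xz}^2$, summed over active pairs. In a triangle $x,y,z$ we have $\omega_{xz}\le e\max\{\omega_{xy},\omega_{yz}\}$ if one of the two legs is at most $D$, and $\omega_{xz}\le2^m\max\{\omega_{xy},\omega_{yz}\}$ always. By (\ref{T2}) the drift of $\mathcal J$ is at most
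\[
C\big(\|T\|+2^m\|T^>\|+4^m\max I\big)\mathcal J\le C'\mathcal J,
\]
with $C'$ independent of $m$. As $m$ is arbitrary, the maximal inequality shows that w.o.p.\ $T_{xz}$ is negligible for active pairs farther apart than $D_1=Dg^{b/30}$.

Let $a_x$ be the flux from $x$ to the frozen orbitals farther than $D_1\log^3g$ from a given probe $x_0$. The sum $\sum_xa_xe^{-|x-x_0|/D_1}$ over active $x$ is initially negligible, and it grows in mean at a bounded rate. So it remains negligible. Finally, the flux between two frozen sets has drift at most $C\sum_ya_ya_y'$, where $a_y,a_y'$ are the fluxes from $y$ to these sets. If the sets are far apart, one factor in each term is negligible. $\Box$

A \emph{sweep} is a family of fair moves, one for each active probe. Each move either has $|w|=1$ or has $|w|\le\upsilon$, and $\E|w_y|^2\le C\upsilon_y$, where $\upsilon_y\le1$ and
\[
\|T\,\mathrm{diag}(\upsilon_y)^{1/2}\|^2\prec\upsilon,\qquad\sqrt\tau\prec\upsilon\le\eps .
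\]

\begin{lemma}\label{l:sweep}
W.o.p., throughout a sweep, (\ref{ti}) persists and $\cT$ changes by $O_\prec(\upsilon)$. Apart from the moves of $x$ and $z$ themselves, $S_{xz}$ changes by $O_\prec(\sqrt\iota)$. The range grows at most by a factor $g^{b/20}$, and the last assertion of Lemma \ref{l:round} holds.
\end{lemma}
\textit{Proof.} Make the moves at independent rate one times, so that w.o.p.\ the sweep is over by time $\log^2g$. By (\ref{move}), a probe that stays open has its row and column multiplied once by $1+O(\upsilon)$. Apart from this, $\cT$ has drift $\theta\sum_y\E|\zeta_y|^2\cT_{xy}\cT_{yz}$, of norm $O_\prec(\upsilon)$, and a martingale part which is estimated as above. By (\ref{T2}), $I_x$ and $\mathcal J$ grow at rate $O_\prec(\sqrt\upsilon)$, where now $D$ is the initial range. The rest of the preceding proof applies unchanged. $\Box$

\section{Removal of a defect}\label{s:defect}

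\begin{lemma}\label{l:defect}
Consider a state of range $R$ with at most $Cg$ probes per cell. Suppose that outside a square of side $20R$ it is $O(\eps)$-regular, with $|s_x-s|\prec\eps^2$ and $T_{xy}\le2g^{-1/2}$. Suppose that this square lies in $\Omega$, at distance at least $g^3$ from its boundary. Put $p=g^{-\beta_1}$ and $\alpha=p^{1/4}$.

One can supplement the round with parameter $p$ by fair moves, which end by closing some probes within distance $g^2$ of the square, so that the following holds with probability at least $1-g^{C-q/4}$, where $C$ is absolute. The resulting state has range $O_\prec(1)$ in the new unit, it satisfies (\ref{ti}) with $\tau=\iota=\alpha$ and $|s_x-s|\prec\eps^2$, and $\cT$ obeys the bound of Proposition \ref{p:hom}(ii) with $\delta=\eps$. No probes are excepted.
\end{lemma}
\textit{Proof.} \emph{Step 1: the set $\cZ$.} Let $\cZ_0$ consist of the probes in the concentric square of side $30R$. Let $\cZ_1$ be the set of other probes at which $(\cT-\cK)1_{\cZ_0}$ exceeds $\sqrt\eps$. For $i\ge1$ let $\cZ_{i+1}$ be the set of further probes at which $T1_{\cZ_i}>\sqrt\eps$. By regularity $|\cZ_{i+1}|\prec\eps|\cZ_i|$, so the process stops after a bounded number of steps. Put $\cZ=\bigcup\cZ_i$.

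Let $\mathcal E$ be the part of the sum (\ref{energy}) with $x,y\notin\cZ$. It differs by $O_\prec(\sqrt\eps)$ in norm from the Laplacian of $\cK$ on the complement of $\cZ$. By (\ref{ward}), $\mathcal D\prec\mathcal E$.

\emph{Step 2: reducing the leak.} During a time $\log g$ let each $y\in\cZ$ make moves at rate one, with $w$ uniform on $|w|=1/q$. For $x\notin\cZ$, Taylor's formula shows that such a move increases $|S_{xz}|^{2q}$ in mean by at most
\[
C|S_{xy}|^2|S_{yz}|^2\big(|S_{xz}|^{2q-2}+|S_{xy}|^{2q-2}\big),
\]
and that it multiplies $|S_{xy}|^{2q}$ by at most $C$. These constants are independent of $q$. The matrix $|S_{yz}|^2$ is doubly stochastic, so $\sum_{z\neq x}|S_{xz}|^{2q}$ grows in mean at a rate at most $C$. Outside an event of probability $g^{C-q/4}$ we therefore have $T_{xz}\le Cg^{-1/4}$ for all $x\notin\cZ$ near the square, all $z$ and all times. Rows at distance more than $R$ from $\cZ$ change negligibly, by Lemma \ref{l:fair}(i).

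The form $\mathcal E$ has a nonnegative drift. Its martingale part, and the change of $s_x$ for $x\notin\cZ$, are $O_\prec(g^{-1/8})$, as in Lemma \ref{l:round}. So (\ref{coer}) holds at the end, by (\ref{ward}).

Consider now $\Theta=\sum_{y\in\cZ}(\theta_y+g^{-1/2})^{1/2}$. A move of $y$ multiplies $\theta_y$ by $(1-|w|^2)/|1-ws_y|^2$. This factor has mean at most $1$. Moreover, either its mean is at most $1-cq^{-2}$ or its variance is at least $cq^{-2}$. The other $\theta_x$ are supermartingales. By concavity the drift of $\Theta$ is at most $-cq^{-2}\Theta+C|\cZ|g^{-1/4}$, and its jumps are $O(g^{1/4})$. So w.o.p.\ the final leak is $O_\prec(g^{1-c/q^2})$. We choose $c_1$ so that this is at most $m=p^2g$.

\emph{Step 3: the round.} The state is now admissible with a defect. Apply Lemma \ref{l:round} with $\cZ$ frozen, and call the result $S^o$. The leak is a supermartingale with bounded jumps, and only $O_\prec(g/p)$ closings affect it non-negligibly. So w.o.p.\ it stays below $2m$.

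Now close $\cZ$, and let $\Delta$ be the resulting change of $S$ on the remaining probes. The quantity in braces in Lemma \ref{l:fair}(i), with $P=1_{\cZ^c}$, equals a constant minus $2\Re\Tr(S^o)^*\Delta$. It is thus a martingale with bounded jumps, and w.o.p.\ $\|\Delta\|_2^2\le Cm$. The set $Y_0=\{x:\|1_x\Delta\|_2^2>\alpha\}$ has at most $Cm/\alpha$ elements. It lies within distance $O_\prec(1)$, in the new unit, of the square.

\emph{Step 4: enlarging $Y_0$.} Let $\gamma=g^{-q}$ and $\Gamma_Y=\gamma+S_{Y^cY}^*S_{Y^cY}$. Starting from $Y=Y_0$, add a probe $x$ to $Y$ as long as there is one with
\begin{equation}\label{lev}
\tr S_{xY}\Gamma_Y^{-1}S_{xY}^*>\alpha .
\end{equation}
To bound the number of additions, put $\Psi=\log\det\Gamma_Y-2\sum_{x\in Y}\log\theta_x^o$. Removing the row $x$ lowers $\log\det\Gamma_Y$ by at least $\alpha$. By Fischer's inequality, adding the column $x$ raises it by at most $2\log(\theta_x+\gamma)$. So
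\[
\Psi\le C|Y_0|+C\sum_{x\in Y}|\Delta_{xx}|-\tfrac12\alpha|Y| .
\]
For a lower bound write $S_{YY}=\mathrm{diag}(s_x^o)+O$ and $1-S_{YY}^*S_{YY}=(\theta^o)^{1/2}(1-X)(\theta^o)^{1/2}$. Then $X\le1$, $\|X\|_2\le C\|O\|_2$ and $\Tr X\le C\|O\|_2^2+C\sum|\Delta_{xx}|$. Since $\log(\gamma+1-x)\ge-x-C_qx^2\log g$ for $x\le1$,
\[
-\Psi\le C_q\|O\|_2^2\log g+C\sum_{x\in Y}|\Delta_{xx}| .
\]
As long as $|Y|\le pg$, Proposition \ref{p:hom}(i) and (\ref{r1}) give $\|T^o1_Y\|\prec\sqrt p$, and so $\|O\|_2^2\prec m+\sqrt p\,|Y|$. Also $\sum|\Delta_{xx}|\le C(m|Y|)^{1/2}$. Comparing the two bounds, we find that the process stops with $|Y|\prec m/\alpha^2=p^{3/2}g$. Each added probe is within range of the previous ones, so $Y$ stays within distance $g^2$ of the square.

\emph{Step 5: closing $Y$.} Let $\Delta'$ be the change of $S$ when $Y$ is closed. Let $\Pi$ be the spectral projection of $S_{Y^cY}S_{Y^cY}^*$ on $(\gamma,\infty)$. Since (\ref{lev}) fails for all $x\notin Y$, we have $\|1_x\Pi\|_2^2\le2\alpha$. By Lemma \ref{l:fair}(i), $\E\|(1-\Pi)\Delta'\|_2^2\le2\gamma|Y|$. Since $\|\Delta'\|\le2$, with the required probability
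\[
\|1_x(\Delta+\Delta')\|_2^2\le C\alpha\qquad\text{for all remaining }x .
\]
This gives the bounds on $T$, $I$ and $s_x$. By Schur's test, $\cT$ differs from $\cT^o$ by $O(\sqrt\alpha)\le\eps^2$.

To control the range, first close $Y\setminus Y_0$ with $Y_0$ frozen. This is a sweep with $\upsilon=\sqrt\alpha$. The subsequent closing of $Y_0$ affects only rows within range of $Y_0$, by Lemma \ref{l:fair}(i). $\Box$

\section{The inductive step}\label{s:step}

We assume Proposition \ref{p:ind} up to level $k$, and use the unit $\ell_k$.

\begin{lemma}\label{l:decay}
In any partial state that contains the level $k$ state of the square of radius $R$ around a cell $a$, the probes of $a$ have range $R$, w.o.p. If the radius is $g^3$ and $V$ is the outside of the square, then w.o.p.\ $\|1_V\eta^{1/2}G1_a\|_2$ is negligible. Here $1_a$ includes the closed orbitals.
\end{lemma}
\textit{Proof.} We use the lemma only for partial states without moves of higher levels. For $k=0$ it follows from Appendix A.

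For $k\ge1$ take $m$ concentric rings as in $(B_k)$, at spacing $3g^{b/2}$, with $m\asymp g^{b/2}$ or $m=g^2$ respectively. First make only the moves of their level $k$ states. These states are independent and are separated by untouched bands. Outside an event of probability $e^{-m}$, at least half of the rings satisfy the bound of $(B_k)$, and we retain only these. By (\ref{cut}), the flux across such a ring is at most $C/g$ whatever is done beyond the two adjacent bands.

The middle thirds of the retained rings divide the rest of the plane into $Y_0,Y_1,\dots$, counted from the centre. Put $V_i=\bigcup_{i'\ge i}Y_{i'}$. Complete the moves in $Y_1,Y_2,\dots$ in this order. Before $Y_i$ is treated it contains an untouched band, so (\ref{cut}) gives
\[
\|S_{V_{i+1}Y_0}\|_2\le C\|S_{V_{i+1}Y_i}\|_2\|S_{Y_iY_0}\|_2 .
\]
By Lemma \ref{l:fair}(ii), after $Y_i$ is treated, the conditional mean of $\|S_{V_{i+1}Y_0}\|_2^{1/2}$ is at most $Cg^{-1/4}$ times the previous value of $\|S_{V_iY_0}\|_2^{1/2}$. Hence w.o.p.\ the flux from $Y_0$ to the outermost region is at most $e^{-m}$.

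The remaining moves lie in these two regions, and Lemma \ref{l:fair}(i) gives the first claim. For the second, make the moves in $Y_0$ last and use Lemma \ref{l:fair}(ii) again. This costs a factor $\|\eta^{1/2}G1_a\|_2\le C\sqrt W\ell_k\le e^{Cg}$, by $(C_k)$, which is harmless since $m=g^2$. $\Box$

\begin{proposition}\label{p:level}
Let $\Omega$ be a square or a ring of thickness at least $g^{b/3}\ell_{k+1}$. Start from the level $k$ state of its $2\ell_{k+1}$-neighbourhood. Suppose that there are no bad cells in the $\ell_{k+1}$-neighbourhood. Then w.o.p.\ the thinning can be completed in $\Omega$, except in a margin of width $g^{b/4}\ell_{k+1}$, with the following result in the unit $\ell_{k+1}$:
\[
\text{the state is $O_\prec(\eps^{4/3})$-regular with }n=g_{k+1},\qquad T_{xy}\prec1/g,\qquad |s_x-s^{(k)}|\prec\eps^2,
\]
and the range is at most $g^{b/10}$. From the end of the first round on, the state is at all times $O_\prec(\eps^{1/16})$-regular, with range $O_\prec(1)$, in the unit $\ell(t)$.

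If there are bad cells, but all of them lie in a square of side $10R\ell_k$, the statement about the final state holds outside an additional event of conditional probability $g^{C-q/4}$.
\end{proposition}
\textit{Proof.} By Lemmas \ref{l:decay} and \ref{l:fair}(i), w.o.p.\ the rows of $S$ near a cell differ negligibly from those in the state used to define its goodness. So the state is $O(\eps)$-regular away from the bad cells. Replace $n_a,\sigma_a$ on bad cells by $n^{(k)},\sigma^{(k)}$. We get bounded multiples of $g$ with these means, independent at distance $10R$. Hoeffding's inequality gives $\bar\delta\le\eps^2$ for $p=g^{-\beta_1}$, with $n=n^{(k)}$ and $\sigma=\sigma^{(k)}$.

Make a first round with this $p$. If there are bad cells, shrink $\Omega$ slightly so that they are at distance at least $g^3$ from its boundary, and use Lemma \ref{l:defect} if they are inside. The extra probes closed there would have been discarded later in any case. Their final values have the same law, since all moves are fair. The conditioning of the exponential times is on an event of probability at least $1/2$, so it at most doubles the exceptional probabilities. After the first round the state is $O_\prec(\eps^{4/3})$-regular, with $\tau\le g^{-\beta_1/4}$.

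Divide the rest of the epochs into a bounded number of rounds with $g^{-2\beta}\le p\le g^{-\beta}$. After each round change the unit and shrink the region by the required margin. By Lemmas \ref{l:reg} and \ref{l:round} and Proposition \ref{p:hom}(ii), the state remains $O_\prec(\eps^{4/3})$-regular. The counts in Definition \ref{d:reg} follow from (\ref{hom}), or from the bound on $\bar\delta$, and independent sampling.

A square of side $g\ell(t)$ contains $O(g^3)$ probes at the start of an epoch, and each survives the epoch with probability $O(g^{-24})$. So a current cell contains a pruned probe with probability at most $g^{-19}$, and w.o.p.\ it contains $O_\prec(1)$ of them. Thus pruning is a sweep with $\upsilon=\sqrt\tau$.

All pairs that remain after pruning were out of range at the start of the epoch. By (\ref{r1}) and (\ref{r2}), an epoch therefore changes the parameters in (\ref{ti}) as
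\[
(\tau,\iota)\mapsto(\iota,\tau^2+1/g).
\]
After $J$ epochs both are $O_\prec(1/g)$. The last thinning rule is not invoked, by regularity.

It remains to consider an intermediate time in a later round, when a fraction $p'$ of the probes is left. For $p'\le\eps^{1/4}$ we use Proposition \ref{p:hom}(ii). For $p'\ge\eps^{1/4}$, replacing $\cT$ by $\cK$ in the definition of $\hat\cT$, and sums by integrals, costs $O_\prec(\eps/p'^2)$. The result is the Fourier multiplier $p'\hat K/(1-(1-p')\hat K)$, which equals $1/(1+|\xi|^2/p')$ within this error. $\Box$

\textit{Proof of $(A_{k+1})$ and $(B_{k+1})$.} Apply Proposition \ref{p:level} to the region in question, and also to the squares used to define the $\hat s_x$. By Lemma \ref{l:fair}(i), moves in the margins or outside have a negligible effect on the inner rows. In particular $\hat s_x-s_x$ is negligible. Tuning is a sweep. After it the state is $O_\prec(\eps^{1.1})$-regular, with $T_{xy}\prec1/g$, $|s_x-s^{(k+1)}|\prec g^{-1/2}$ and range at most $g^{b/4}$. So the cell is good.

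At most $g^{24J+1}$ cells of level $k$ are involved. If $P_k$ is the probability of a bad cell, we obtain
\[
P_{k+1}\le(g^{24J+1}P_k)^2+g^{24J+C-q/4}P_k+g^{-N-1}.
\]
Since $J=O(\log q)$, we can fix $q$ so that $24J+C-q/4\le-1$. As $g_{k+1}\asymp g_k$, this gives $(A_{k+1})$.

For a ring as in $(B_{k+1})$, there are no bad cells with probability at least $1-g^{-2}$. At level $k$ the flux between the two sides of its middle third is negligible. To see this, apply (\ref{cut}) with $G_1=G_2$ along the middle line and use the second claim of Lemma \ref{l:decay}. By Lemmas \ref{l:round} and \ref{l:sweep} this flux stays negligible during the rounds and sweeps. The moves in the margins are covered by Lemma \ref{l:fair}(i). $\Box$

\section{Weak antilocalization}\label{s:wal}

We follow the passages from level $k-k_*$ to level $k+1$, where $k_*$ is a large constant depending on $\beta$. During this time $g$ changes by a bounded factor. Let $L_*=g^3\ell_{k+1}$ and $f(x)=f_*(x/L_*)$, where $f_*\in C_0^\infty$ and $\int|\nabla f_*|^2=1$. We make the moves in shrinking squares that contain a large neighbourhood of $\mathrm{supp}\,f$.

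The region has size polynomial in $g$. So, for $N$ large, we may stop the process when a bad cell appears or a conclusion of Proposition \ref{p:level} fails, at a cost $O(g^{-2})$ in all means below. Put
\[
Q=\frac12\sum_{x,y}|S_{xy}|^2(f_x-f_y)^2,\qquad M=S^*fS-f,\qquad\mu_y=M_{yy}.
\]
Then $\sum|M_{xy}|^2=2Q$. By Taylor's formula and the definition of $\sigma^{(k)}$,
\begin{equation}\label{Qs}
\E Q=(1-|s^{(k)}|^2)\,\sigma^{(k)}+O(1/g)\qquad\text{at level }k .
\end{equation}

To compute the effect of a move of $z$, subtract the constant $f_z$ from $f$ and use (\ref{move}). For $x,y\ne z$,
\begin{equation}\label{dM}
M'_{yx}-M_{yx}=\zeta M_{yz}S_{zx}+\bar\zeta S_{zy}^*M_{zx}+|\zeta|^2S_{zy}^*\mu_zS_{zx}.
\end{equation}
By self-duality $(SfS^*-f)_{zz}=\tilde\mu_z$. Hence
\begin{equation}\label{dQ}
\E Q'-Q=-\E|\zeta|^2\langle\tilde\mu_z,\mu_z\rangle=\E|\zeta|^2\,[\mu_z].
\end{equation}

First we treat the initial levels, one passage at a time. By Proposition \ref{p:level}, thinning changes (\ref{Qs}) by $O_\prec(\eps^{4/3}g)$. By (\ref{dQ}) and (\ref{hom}), tuning changes it by $O_\prec(\eps^2g)$. After $O(\eps^{-1.1})$ levels we have $s^{(k)}=0$. During these levels and the next $k_*$, the quantity (\ref{Qs}) changes only by a factor $1+o(1)$, and $\log\ell_k=o(W)$. So $(C_k)$ holds for them. For all later levels it is a consequence of the next proposition.

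\begin{proposition}\label{p:wal}
If $s^{(k-k_*)}=0$, then $\sigma^{(k+1)}\ge\sigma^{(k)}+c\log(\ell_{k+1}/\ell_k)$.
\end{proposition}
\textit{Proof.} Let $t$ be the thinning time, continued through the levels; sweeps take no time. Write $\ell_t$ for the current unit and $K_t$ for the kernel $K$ in this unit. Put
\[
\kappa=\kappa_t=\ell_t/L_*,\qquad\eps_1=\eps^{1/16},\qquad\delta=\eps_1^{1/20}.
\]
After the first passage the state is always $O_\prec(\eps_1)$-regular, with $T_{xy}\prec1/g$, $|s_x|\prec\eps^2$ and range $O_\prec(1)$. There are $O(g/\kappa^2)$ relevant probes. We have $\|M\|\prec\kappa$, and by (\ref{hom})
\begin{equation}\label{mu0}
\sum_{x\in a}|\mu_x|^2\prec\eps_1^2\kappa^2g,\qquad\|\mu\|^2\prec\eps_1^2g .
\end{equation}
We use the following quantities, where $x\neq y$:
\[
N_{xy}=M_{yx}S_{xy},\qquad A=\sum_y[\mu_y],\qquad B=\sum_{x,y}[N_{xy}].
\]
Note that $\sum|N_{xy}|^2\prec Q/g\prec1$.

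\emph{Step 1: the entries of $M$.} Integrate (\ref{dM}) from time $t-10\log g$. The initial value is $O(\kappa/g)$. The martingale part has jumps $O_\prec(\kappa g^{-1/2})$ and variance rate $O_\prec(\kappa^2/g)$. The drift is $S^*(\E|\zeta|^2\mu)S$, without the terms $z=x,y$. By (\ref{mu0}) we get, w.o.p., $M=M^{(1)}+M^{(2)}$ with
\begin{equation}\label{M12}
|M^{(1)}_{xy}|\prec\kappa g^{-1/2},\qquad|M^{(2)}_{xy}|\prec\eps_1\kappa,\qquad\|M^{(2)}\|_2\prec\eps_1\sqrt g .
\end{equation}

\emph{Step 2: a cancellation.} For a scalar function $h$ let $C_y(h)=(ShM)_{yy}$. We claim that if $h$ is deterministic, $|h|\le1$ and $\ell_t|\nabla h|\le\eps^{-5}$, then w.o.p.
\begin{equation}\label{Cy}
|C_y(h)|\prec\eps_1\kappa\qquad\text{at time }t .
\end{equation}
For $r\le t$ let $h_r$ solve $\partial_rh_r=h_r-K_r*h_r$ with $h_t=h$. It is the convolution of $h$ with a probability measure.

Since $SM=fS-Sf$, we have $C_y(1)=0$. So at a move of $z$ we may replace $h$ by $h'=h-h_z$. By (\ref{move}) and (\ref{dM}), the linear part of the increment of $C_y(h)$ is
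\[
\zeta S_{yz}(Sh'M)_{zy}+\zeta(Sh'M)_{yz}S_{zy}+\bar\zeta(Sh'S^*)_{yz}M_{zy},
\]
and its mean is
\[
\E|\zeta|^2\big\{S_{yz}(Sh'S^*)_{zz}M_{zy}+(Sh'S^*)_{yz}\mu_zS_{zy}\big\}.
\]
All nonlinear terms are $O_\prec(\kappa|S_{yz}|)$. By (\ref{M12}) the variance rate is $O_\prec(\eps_1^2\kappa^2)$. By (\ref{mu0}) the second term of the mean sums over $z$ to $O_\prec(\eps_1\kappa)$.

In the first term, $(Sh'S^*)_{zz}=-(\Lambda h)_z$ equals $(K_r*h-h)(z)$, up to an error whose $\ell^2$ norm on each cell is $O_\prec(\eps_1\sqrt g)$. So this term sums to $C_y(K_r*h-h)+O_\prec(\eps_1\kappa)$. Thus $C_y(h_r)$ has drift $O_\prec(\eps_1\kappa)$. A sweep contributes no more, because either $\E|\zeta|^2\le C\upsilon$ or only $O_\prec(1)$ nearby probes move. Integrating from $t-10\log g$ proves (\ref{Cy}).

\emph{Step 3: the smooth part of $\mu$.} Let $\Sigma=|\langle\mu,\cK\mu\rangle|$. We prove that, during the last two passages,
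\begin{equation}\label{Sig}
\E\|\mu\|^2\prec1,\qquad\E\Sigma\prec\delta .
\end{equation}
In the unit $\ell_t$, let $h^u$ be the translate by $u$ of the function with Fourier transform $e^{-\delta^2|\xi|^2}(1+|\xi|^2)^{-1/2}$. It decays exponentially, is $O(\delta^{-1})$, and has gradient $O(\delta^{-2})$. We have
\begin{equation}\label{Sh}
\Sigma\prec\delta\|\mu\|^2+g^{-1}\int|\langle h^u,\mu\rangle|^2du ,
\end{equation}
and the relevant $u$ fill an area $O(\kappa_t^{-2})$.

Let $t$ lie in the $j$-th passage. We follow $\langle h^u_r,\mu(r)\rangle$, with $h_r$ defined as in Step 2, from the beginning of passage $j-1$. At that time it equals $-\sum_a\nabla h\cdot\sigma_a\nabla f$, up to a Taylor error $O(\kappa_t)$. The $\sigma_a$ have a common mean and are independent at distance $10R$, and the two units differ by a factor at least $g^{12}$. Also $\ell_t/L_*\le g^{-3}$. So this initial value is $O(\kappa_t)$ in mean square, after an integration by parts in its mean.

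A move of $z$ changes $\langle h,\mu\rangle$ by $2\Re\zeta(C_z(h))_0-|\zeta|^2\langle(\Lambda h)_z,\mu_z\rangle$. The drift cancels against $\partial_rh_r$, up to $-\langle\Lambda h+K_r*h-h,\mu\rangle$. The first factor here is unchanged by adding constants to $h$. On each cell of time $r$ its norm is therefore $O_\prec(\eps_1\delta^{-2}\sqrt g\,\ell_r/\ell_t)$. Hence the remaining drift, including that of the sweeps, is $O_\prec(\eps_1\delta^{-2}\sqrt g)$ times the norm of $\mu(r)$ within distance $O_\prec(\ell_t)$ of $u$.

For the martingale part, $O_\prec(g\ell_t^2/\ell_r^2)$ probes contribute at time $r$. If $\ell_r\le\delta^5\ell_t$, we use the trivial bound $|C_z(h)|\prec\delta^{-2}\kappa_r\ell_r/\ell_t$. Otherwise we use (\ref{Cy}). The total variance is $O_\prec(\delta g\kappa_t^2)$; the fluctuation of $|\zeta|^2$ adds no more, by (\ref{mu0}).

Let $m_j$ be the supremum of $\E\|\mu\|^2$ over the $j$-th passage. Inserting these estimates in (\ref{Sh}) gives
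\begin{equation}\label{Sm}
\E\Sigma\prec\delta(1+m_{j-1}+m_j).
\end{equation}
By (\ref{dM}), closing $z$ removes $\mu_z$ and adds $\zeta N_{zy}+\bar\zeta N_{zy}^*+|\zeta|^2S_{zy}^*\mu_zS_{zy}$ to $\mu_y$. Using $\E\zeta^2=0$ and regularity, we obtain
\begin{align}
\frac d{dt}\E\|\mu\|^2&\le-\tfrac12\E\|\mu\|^2+2\E\Sigma+O_\prec(1),\label{dmu}\\
\frac d{dt}\E A&=-\E A+2\E B+O_\prec\big(\E\Sigma+\eps_1\E\|\mu\|^2+\eps_1\big).\label{dA}
\end{align}
The same formulas show that a tuning changes the means of $Q$, $\|\mu\|^2$, $A$ and $B$ by $O_\prec(\eps_1+\eps_1\E\|\mu\|^2)$. A pruning affects a cell with probability at most $g^{-19}$, so it changes them by $O(1/g)$.

From (\ref{Sm}) and (\ref{dmu}) we get $m_j\prec1+\delta(m_{j-2}+m_{j-1}+m_j)$. Initially $m_j\le g$. This yields (\ref{Sig}) if $k_*$ is a large enough multiple of $1/\beta$.

\emph{Step 4: the sign of $B$.} Each $N_{xy}$ is removed at rate two. At a move of another probe $z$ it changes by
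\[
\zeta(X_1+X_2)+\bar\zeta X_3+|\zeta|^2\big(S_{zy}^*N_{xz}S_{zy}+S_{zy}^*\mu_zS_{zx}S_{xy}\big)+\dots,
\]
where
\[
X_1=M_{yz}S_{zx}S_{xy},\qquad X_2=M_{yx}S_{xz}S_{zy},\qquad X_3=S_{zy}^*M_{zx}S_{xy}.
\]
The omitted terms are $(\zeta^2M_{yz}+\zeta|\zeta|^2S_{zy}^*\mu_z)S_{zx}S_{xz}S_{zy}$.

The squares of all nonlinear terms sum to $O_\prec(\eps_1^2)$. The drift terms that contain $\mu$ have $\ell^2$ norm $O_\prec(g^{-1/2}\|\mu\|)\prec\eps_1$. The other drift term is $\cT^*$ applied to $z\mapsto N_{xz}$. We may replace $\cT^*$ by $\cK$, and by (\ref{Cy})
\[
\sum_zK(y-z)(N_{xz})_0=\big(C_x(K(y-\cdot))\big)_0+O_\prec(\eps^2\kappa)\prec\eps_1\kappa .
\]
Therefore
\begin{equation}\label{dB}
\frac d{dt}\E B=-2\E B+\E\sum_{x,y,z}\big([X_1+X_2]+[X_3]\big)+O_\prec(\eps_1).
\end{equation}

Regularity has the following meaning for such sums. In a sum over $z,x$ of $\alpha_z\beta_x$ times an entry of $S_{zx}\otimes\bar S_{zx}$, we may replace $S_{zx}$ by a matrix $\Gamma$ with independent complex Gaussian entries and $\E|\Gamma|^2=K(z-x)/n$, and average over $\Gamma$. The error is $O_\prec(\eps_1\|\alpha\|\|\beta\|)$. We apply this with the third index fixed. By (\ref{M12}), the total error of each such replacement is $O_\prec(\eps_1)$. For $2\times2$ matrices $U,V$,
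\begin{equation}\label{gauss}
\E\,[U\Gamma V]=\E|\Gamma|^2\Big(|U|^2|V|^2-\tfrac12|VU|^2\Big)\ge0 .
\end{equation}
So the sums of $[X_1]$ and of $[X_2]$ are nonnegative, up to the error.

For their cross term we use $\tilde X_2=S_{yz}S_{zx}\tilde M_{yx}$, which has the same middle factor as $X_1$. After the replacement, the sum over $x$ contains $K(z-x)$ times entries of $\tilde M_{yx}^*S_{xy}=\widetilde{S_{yx}M_{xy}}$. By (\ref{Cy}), the cross term is $O_\prec(\eps_1)$.

In $X_3$ we replace first $S_{zy}$, using (\ref{gauss}) with $U=1$, and then $S_{xy}$. This gives
\begin{equation}\label{src}
\sum_{x,y,z}[X_3]=\frac1{2n}\sum_{z,x}|M_{zx}|^2(K*K)(z-x)+O_\prec(\eps_1).
\end{equation}

It remains to show that a fixed part of $\sum|M_{zx}|^2\asymp g$ comes from bounded $|z-x|$. Write $\partial_\varphi X=\varphi X-X\varphi$. Let $\varphi$ be a smooth compactly supported function on the scale $L_*$, equal to a coordinate divided by $L_*$ near $\mathrm{supp}\,f$. Applying $\partial_\varphi$ twice to $S^*S=1$ gives $\|\partial_\varphi S\|_4^2\le\|\partial_\varphi^2S\|_2$, and similarly for $f$. Since $M=S^*\partial_fS$,
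\[
\|\partial_\varphi M\|_2\le\|\partial_\varphi^2S\|_2^{1/2}\|\partial_f^2S\|_2^{1/2}+\|\partial_\varphi\partial_fS\|_2\le C\kappa\sqrt g .
\]
In the last step we replaced $T$ by $\cK$, whose fourth moment is bounded. Thus $\sum|M_{zx}|^2|z-x|^2\le Cg$ in the unit $\ell_t$, and (\ref{src}) is at least a constant $c>0$.

Now (\ref{dB}) gives $\E B\ge c$ after a time $O(\log g)$. Then (\ref{dA}) and (\ref{Sig}) give $\E A\ge c$ throughout the last passage. By (\ref{dQ}), $\E Q$ increases during this passage by at least $ct_k$, and (\ref{Qs}) completes the proof. $\Box$

This finishes the proof of Proposition \ref{p:ind}.

\medskip
\textit{Proof of Theorem \ref{thm}.} Given $L\ge W$, choose $k$ and $t$ with $\ell(t)\asymp L$. By $(C_k)$, $g=g_k\ge c(W+\log L)$. Run the construction up to this time in a large square. With probability at least $1-g^{-N-1}$ the state is regular around the annulus. Then $\Phi_0=\Phi(\Omega_{\rm in},\Omega_{\rm out})\ge cg$, and the annulus contains $O(g)$ probes.

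Close these probes. The inner product of the block $S_{\rm out,in}$ with its present value is a martingale with bounded jumps. So w.o.p.\ it stays above $\Phi_0/2$, and the final flux is at least $m=cg/4$.

For any state, let $\Psi$ be the mean of $\min\{\Phi(\Omega_{\rm in},\Omega_{\rm out}),m\}$ after the probes of the annulus have been closed. Under fair moves in the annulus $\Psi$ is a martingale. Under fair moves in the reservoirs it is a supermartingale, by Lemma \ref{l:fair}(i) and concavity. Comparing the initial state with the one just constructed, we get
\[
\E\min\{\mathfrak g_L,m\}\ge m(1-2g^{-N-1}).
\]
Hence $\mathbf P\{\mathfrak g_L<m/2\}\le4g^{-N-1}$. $\Box$

\medskip
\textit{Proof of Corollary \ref{cor}.} Apply the resolvent identity twice: first cut off $\Omega_{\rm out}$, and then restore the random potential in $\Omega_{\rm in}$. The resolvents restricted to a reservoir have norm at most $1/\lambda$. This gives
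\[
\mathfrak g_L^{1/2}\le C\Big(1+\max_{x\in\Omega_{\rm in}}|v_x|\Big)\big\|1_{|j|=2L}\,G^{(L)}1_{\rm in}\big\|_2 .
\]
The maximum is at most $L^4$ with probability $1-O(1/L)$, and Theorem \ref{thm} gives the claim. $\Box$

\section{Appendix A: Concentration and the initial state}

We use the matrix Freedman inequality \cite{Tr}. Let $X_i$ be $d\times d$ martingale differences with $\|X_i\|\le\rho$. Suppose that the sums of the conditional means of $X_i^*X_i$ and of $X_iX_i^*$ have norm at most $v$. Then
\[
\mathbf P\Big\{\sup_m\Big\|\sum_{i\le m}X_i\Big\|\ge u\Big\}\le2d\exp\Big(-\frac{u^2/2}{v+\rho u/3}\Big).
\]
It extends to our jump processes by discretizing time. For $d\le g^C$ it gives the bound $O_\prec(\sqrt v+\rho)$, w.o.p.

In the initial state $S_{jj'}=\mathsf s_{j-j'}U_j^*U_{j'}$, where $\mathsf s$ is the kernel of $1+2i\lambda(\mathcal A-E-i\lambda)^{-1}$. This kernel decays exponentially and has the symmetries of the lattice. For a unit vector $e$,
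\[
\mathsf s_e=\frac{i\lambda}2\int\frac{x\,d\nu(x)}{x-E-i\lambda},
\]
where $\nu$ is the even spectral measure of $\mathcal A$. The integral has a nonzero imaginary part for $E\ne0$ and a positive real part for $E=0$. So $|\mathsf s_e|\ge c$ and $\theta=1-|\mathsf s_0|^2\ge c$ on $I$.

For orbitals at sites $j\ne j'$ we take the kernel of $\cK$ to be $|\mathsf s_{j-j'}|^2/\theta W$, and we take it to be zero within a site. By unitarity of the $U_j$ and by symmetry, (\ref{hom}) holds with negligible error and with $\sigma\asymp W$.

To obtain $(A_0)$, let $U$ be Haar distributed in $Sp(W)$. Concentration of measure on $Sp(W)$ \cite{Me} gives $|U_{xy}|^2\prec1/W$ w.o.p. It remains to compare $\sum\langle u'_x,U_{xy}u_yU_{xy}^*\rangle$ with its mean $W^{-1}\sum\overline{(u'_x)_0}(u_y)_0$, uniformly in unit vectors $u,u'$. Split each vector into its entries above and below $W^{-1/4}$.

The two large parts have $\ell^1$ norms at most $W^{1/4}$, so they contribute $O_\prec(W^{-1/2})$. Each other term is a function of $U$ with Lipschitz constant $CW^{-1/4}$. It deviates from its mean by $W^{-1/5}$ with probability at most $\exp(-cW^{1.1})$, which allows a union bound over a net of size $W^{CW}$. Thus $\|\cT-\cK\|\le CW^{-1/5}\le\eps$ near a given cell, w.o.p.

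\section{Appendix B: Proof of Proposition \ref{p:hom}}

W.o.p.\ each cell contains $pn_a+O_\prec(\sqrt{pg})$ points of $F$, and $\sum_{y\in F}T_{xy}\prec p$ for all $x$. In particular $\|\cT_{FF}\|\prec p$. For a function on the plane, $|\!|\!|\psi|\!|\!|^2$ denotes the sum over cells of $\sup|\psi|^2$.

Let $u$ be supported on $Y$, with $\Re\langle u,\Lambda u\rangle=1$. Let $\psi$ be the minimizer $\bar u$ in $\mathcal D(u)$, mollified on a scale $\rho\ge1$. By (\ref{coer}), and because $u=0$ on $F$,
\begin{equation}\label{B1}
\|u-\psi\|\prec\rho,\qquad pg|\!|\!|\psi|\!|\!|^2\prec1,\qquad g|\!|\!|\nabla^j\psi|\!|\!|^2\prec\rho^{2-2j}\quad(j\ge1).
\end{equation}
The logarithmic Sobolev embedding in the plane gives $g\sup|\psi|^2\prec1$. We have $\cT^*1=1+O_\prec(\eps^2)$ up to the leak, so Cauchy--Schwarz yields
\begin{equation}\label{B2}
\|1_F(\cT^*u-d\psi)\|\prec\rho\sqrt p,\qquad d_x=\theta_x/\theta=1+O_\prec(\eps^2).
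\end{equation}
Let $\|r\|_-$ be the supremum of $|\langle u,r\rangle|$ over such $u$. Then $|\langle r',\Lambda_{YY}^{-1}r\rangle|\le\|r'\|_-\|r\|_-$. With $\rho=1$, (\ref{B1}) and (\ref{B2}) give $\|u\|^2\prec1/p$ and $\|\cT v\|_-\prec\|v\|_\star$ for $v$ supported on $F$. The same holds for $\cT^*$. This proves (i).

For (ii), take a unit vector $h$ on the inner part of $F$. Let $\nu$ be $\sum_x(h_x)_0\delta_x$ mollified on the unit scale, and put $\varphi=(-\sigma\Delta+pn)^{-1}\nu$. This function is negligible at the boundary of $\Omega$. Since $\int|\nu|^2\le Cpg$,
\begin{equation}\label{B3}
pg|\!|\!|\varphi|\!|\!|^2+g|\!|\!|\nabla\varphi|\!|\!|^2+g\sup|\varphi|^2\prec1,\qquad
g|\!|\!|\nabla^2\varphi|\!|\!|^2+g\sup|\nabla\varphi|^2\prec p .
\end{equation}
By the bounds on the suprema, the defect and the leak contribute $O_\prec(\sqrt p)$ to the following estimates.

Taylor's formula and (\ref{hom}) give $\|\Lambda\varphi\|\prec\delta+\sqrt p$. The trivial pointwise bound gives $\|1_F\Lambda\varphi\|\prec\sqrt p$. Next, expand the differences in $\langle\psi,\Lambda\varphi\rangle=\frac12\sum T_{xy}\overline{(\psi_x-\psi_y)}(\varphi_x-\varphi_y)$ at the midpoints. Since bilinear interpolation is exact on affine functions,
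\begin{equation}\label{B4}
\langle\psi,\Lambda\varphi\rangle=\sum_a\nabla\bar\psi(a)\cdot\sigma_a\nabla\varphi(a)+O_\prec(\rho^{-2}+\sqrt p).
\end{equation}

Extend $h$ to $\check h=\varphi+e$, where $e=(h-\varphi)1_F$, and let $r=1_Y\Lambda\check h$. By (\ref{hom}) and (\ref{B1})--(\ref{B4}),
\begin{align*}
\langle u,r\rangle&=\langle\psi,\Lambda\varphi\rangle+\langle u-\psi,\Lambda\varphi\rangle-\langle\cT^*u,e\rangle\\
&=\int\big(\sigma\nabla\bar\psi\cdot\nabla\varphi+pn\bar\psi\varphi-\bar\psi\nu\big)+O_\prec\big(\eps^2+\rho^{-2}+\rho(\delta+\sqrt p)\big).
\end{align*}
The integral vanishes. Choosing $\rho=\max\{1,(\delta+\sqrt p)^{-1/3}\}$, we get $\|r\|_-\prec\eps^2+(\delta+\sqrt p)^{2/3}$.

Construct $\varphi'$, $e'$ and $r'=1_Y\Lambda^*\check h'$ in the same way from a second unit vector $h'$. The Schur complement formula gives
\[
\langle h',(d-\hat\cT)h\rangle=\langle\check h',\Lambda\check h\rangle-\langle r',\Lambda_{YY}^{-1}r\rangle
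=\langle\varphi',\Lambda\varphi\rangle+\langle e',e\rangle+O_\prec(\delta^{4/3}+\eps^2+\sqrt p).
\]
By (\ref{B3}), the functions $\varphi,\varphi'$ and their gradients are constant on squares of side $p^{-1/4}$, up to errors that contribute $O_\prec(p^{1/4})$. So only the averages of $\sigma_a$ and $n_a$ over such squares enter the right-hand side. Up to $O_\prec(\bar\delta+p^{1/4})$, its main terms equal
\[
\langle h',h\rangle+\int\big(\sigma\nabla\bar\varphi'\cdot\nabla\varphi+pn\bar\varphi'\varphi-\bar\nu'\varphi-\bar\varphi'\nu\big)
=\langle h',h\rangle-\int\bar\nu'(-\sigma\Delta+pn)^{-1}\nu .
\]
In the new unit, the last integral is $\langle h',\cK'h\rangle$ with a different mollifier. By Schur's test this changes it by $O_\prec(\eps^2+\sqrt p)$. $\Box$

\begin{thebibliography}{99}
\bibitem{AALR} E. Abrahams, P. W. Anderson, D. C. Licciardello, T. V. Ramakrishnan, Scaling theory of localization: absence of quantum diffusion in two dimensions, Phys. Rev. Lett. 42 (1979).
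\bibitem{AENSS} M. Aizenman, A. Elgart, S. Naboko, J. Schenker, G. Stolz, Moment analysis for localization in random Schr\"odinger operators, Invent. Math. 163 (2006).
\bibitem{AM} M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Commun. Math. Phys. 157 (1993).
\bibitem{Bu} M. B\"uttiker, Role of quantum coherence in series resistors, Phys. Rev. B 33 (1986).
\bibitem{DK} H. von Dreifus, A. Klein, A new proof of localization in the Anderson tight binding model, Commun. Math. Phys. 124 (1989).
\bibitem{Dr} R. Drogin, Localization of one-dimensional random band matrices, arXiv:2508.05802.
\bibitem{DYYY} S. Dubova, K. Yang, H.-T. Yau, J. Yin, Delocalization of two-dimensional random band matrices, preprint (2025).
\bibitem{Ef} K. Efetov, Supersymmetry in Disorder and Chaos, Cambridge University Press, 1997.
\bibitem{ER} L. Erd\H{o}s, V. Riabov, The zigzag strategy for random band matrices, arXiv:2506.06441.
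\bibitem{EM} F. Evers, A. D. Mirlin, Anderson transitions, Rev. Mod. Phys. 80 (2008).
\bibitem{FSPB} H. F\"orster, P. Samuelsson, S. Pilgram, M. B\"uttiker, Voltage and dephasing probes: a full counting statistics discussion, arXiv:cond-mat/0609544.
\bibitem{FS} J. Fr\"ohlich, T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, Commun. Math. Phys. 88 (1983).
\bibitem{FM} Y. V. Fyodorov, A. D. Mirlin, Scaling properties of localization in random band matrices: a $\sigma$-model approach, Phys. Rev. Lett. 67 (1991).
\bibitem{GKS} F. Germinet, A. Klein, J. Schenker, Dynamical delocalization in random Landau Hamiltonians, Ann. of Math. 166 (2007).
\bibitem{GR} P. Ghosal, G. Remy, Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices, arXiv:2611.15085.
\bibitem{HLN} S. Hikami, A. I. Larkin, Y. Nagaoka, Spin-orbit interaction and magnetoresistance in the two dimensional random system, Prog. Theor. Phys. 63 (1980).
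\bibitem{KS} R. Kyng, S. Sachdeva, Approximate Gaussian elimination for Laplacians: fast, sparse, and simple, Proc. FOCS 2016.
\bibitem{LY} X. Lai, F. Yang, Localization lengths for two-dimensional random band matrices: exponential lower bounds, arXiv:2609.24426.
\bibitem{Ll} P. Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian, J. Phys. C 2 (1969).
\bibitem{Me} E. Meckes, The Random Matrix Theory of the Classical Compact Groups, Cambridge University Press, 2019.
\bibitem{OA2} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026), github.com/openai/math.
\bibitem{OA3} OpenAI, Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three, preprint (2026), github.com/openai/math.
\bibitem{Sh} T. Shcherbina, Transfer matrix approach for the real symmetric 1D random band matrices, arXiv preprint (2020).
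\bibitem{Tr} J. A. Tropp, Freedman's inequality for matrix martingales, Electron. Commun. Probab. 16 (2011).
\bibitem{We} F. Wegner, Disordered system with $n$ orbitals per site: $n=\infty$ limit, Phys. Rev. B 19 (1979).
\bibitem{YY} H.-T. Yau, J. Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.
\end{thebibliography}

\end{document}
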